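\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label={(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbf N}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\mathbf e}
\newcommand{\Pqm}{\mathcal P_{\mathrm{qm}}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

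\begin{document}

\title[Unique ergodicity for abelian quantum actions]{Quantum unique ergodicity for higher rank abelian quantum actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider joint eigenfunctions of commuting quantized symplectic automorphisms of the torus. In the irreducible setting, Rivi\`ere and Wolf showed that their semiclassical measures have a Lebesgue component of weight at least $1/2$, or $1/2-\varepsilon$ for a well chosen pair of matrices. We prove that the weight is $1$, for any two multiplicatively independent commuting matrices and along every sequence of Planck constants. For a general abelian action without rank one factors, we show that the ergodic components of semiclassical measures are invariant along coisotropic subtori. This gives a necessary and sufficient condition for quantum unique ergodicity of such actions. The results hold for quasimodes of width $o(1/|\log h|)$, and this width is optimal.
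\end{abstract}

\maketitle

\section{Introduction}

On a compact manifold with ergodic geodesic flow, the Quantum Ergodicity Theorem says that the Laplace eigenfunctions in an orthonormal basis equidistribute, apart from a subsequence of density zero. The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak~\cite{RS} predicts that there is no exceptional subsequence in negative curvature. A recent account of the subject is~\cite{No}.

Equidistribution of a full sequence has mostly been obtained for eigenfunctions that are also eigenfunctions of Hecke operators~\cite{Li,BL}. Higher rank provides commuting operators of another kind. Anantharaman and Silberman~\cite{AS} used them, with entropy bounds and measure rigidity, to produce a Haar component in quantum limits on some locally symmetric spaces. Rivi\`ere and Wolf~\cite{RW} carried this strategy over to commuting symplectic automorphisms of $\T^{2d}=\R^{2d}/\Z^{2d}$ and obtained a Lebesgue component of weight $1/2$. The purpose of this article is to show that, in their setting, the Lebesgue component is the whole measure.

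\subsection{Quantum maps}

For each integer $\N\geq1$, the quantization of Hannay and Berry~\cite{HB} provides a Hilbert space $\mathcal H_\N\simeq\ell^2((\Z/2\N\Z)^d)$. On it act a unitary operator $M_\N(\gamma)$ for each $\gamma\in\Sp(2d,\Z)$ and an operator $\Op_\N(f)$ for each $f\in\mathcal C^\infty(\T^{2d})$. The Planck constant is $h=(4\pi\N)^{-1}$. Let $\psi_k\in\mathcal H_{\N_k}$ be unit vectors, with $\N_k\to\infty$. The accumulation points of the distributions
\[
f\longmapsto\langle\Op_{\N_k}(f)\psi_k,\psi_k\rangle
\]
are probability measures, called the \emph{semiclassical measures} of the sequence. We write $\mathcal P((\psi_k)_{k\geq1})$ for the set of these measures.

Most eigenfunctions of an ergodic quantum map equidistribute~\cite{BDB}. For $d=1$, however, some sequences of eigenfunctions put half of their mass on a periodic orbit~\cite{FNDB}.

\subsection{Main results}

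Two commuting matrices $A,B$ are called \emph{independent} if $A^iB^j\neq\mathrm{Id}$ for all $(i,j)\in\Z^2\setminus\{0\}$. By a ratio of eigenvalues we mean $\lambda_i/\lambda_j$ with $i\neq j$, the eigenvalues being listed with multiplicity.

\begin{theorem}\label{t:irreducible}
Let $A\in\Sp(2d,\Z)$ have irreducible characteristic polynomial over $\Q$, and assume that no ratio of its eigenvalues is a root of unity. Let $B\in\Sp(2d,\Z)$ be any matrix that commutes with $A$ and is independent of it. If $\N_k\to\infty$ and the unit vectors $\psi_k\in\mathcal H_{\N_k}$ are eigenfunctions of both $M_{\N_k}(A)$ and $M_{\N_k}(B)$, then
\[
\mathcal P((\psi_k)_{k\geq1})=\{\Leb_{\T^{2d}}\}.
\]
\end{theorem}

Suppose that $A$ has $2m(A)$ real eigenvalues and $4l(A)$ eigenvalues that are neither real nor of modulus one. Then such a $B$ exists exactly when $m(A)+l(A)\geq2$~\cite[\S3.3]{RW}. After replacing $B$ by $B^2$ if necessary, the two quantizations commute, and every $\mathcal H_\N$ has an orthonormal basis of joint eigenfunctions. For the same matrices $A$, \cite[Thm.~1.1]{RW} gives a Lebesgue component of weight $\alpha\geq\frac12-\varepsilon$ for a suitably chosen $B=B_\varepsilon$. Theorem~\ref{t:irreducible} gives $\alpha=1$ for every $B$. Explicit pairs $(A,B)$ can be found in~\cite[\S5]{RW}.

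Invariant Lagrangian subtori prevent unique ergodicity~\cite{Ke}. In the basic example of this situation we obtain the following.

\begin{theorem}\label{t:lagrangian}
Let $\tilde A,\tilde B\in\GL(d,\Z)$ be commuting and independent, and set $A=\Diag(\tilde A,\tilde A^{-T})$ and $B=\Diag(\tilde B,\tilde B^{-T})$. Assume that $\tilde A$ has irreducible characteristic polynomial and that no ratio of eigenvalues of $A$ is a root of unity. Then every semiclassical measure of joint eigenfunctions of $M_\N(A)$ and $M_\N(B)$ is a convex combination
\[
\mu=\alpha\Leb_{\T^{2d}}+\alpha_1\,\nu_1\otimes\Leb_{\T^d}+\alpha_2\Leb_{\T^d}\otimes\nu_2,\qquad \alpha+\alpha_1+\alpha_2=1,
\]
where $\nu_1$ and $\nu_2$ are invariant and have zero entropy for all elements of $\langle\tilde A,\tilde B\rangle$ and of $\langle\tilde A^T,\tilde B^T\rangle$ respectively.
\end{theorem}

In~\cite[Thm.~1.2]{RW} there is a fourth component, of zero entropy, and the weights satisfy $2\alpha+\alpha_1+\alpha_2\geq1-\varepsilon$. Here the fourth component is absent.

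Both statements follow from a result on arbitrary abelian subgroups $\Lambda\leq\Sp(2d,\Z)$. A \emph{joint eigenvalue} is a character $\lambda:\Lambda\to\C^\times$ by which $\Lambda$ acts on some line of $\C^{2d}$. We assume that there is no rank one factor:
\begin{equation}\label{e:HR}\tag{HR}
\text{for every joint eigenvalue $\lambda$, the group $\lambda(\Lambda)$ has rank at least $2$.}
\end{equation}
We denote by $\Pqm(\Lambda)$ the set of semiclassical measures of sequences of \emph{joint quasimodes}. These are the sequences of unit vectors such that, for each $\gamma\in\Lambda$ and some $\beta_k(\gamma)\in\R$,
\begin{equation}\label{e:quasimode}
\big\|M_{\N_k}(\gamma)\psi_k-e^{i\beta_k(\gamma)}\psi_k\big\|=o(1/\log\N_k).
\end{equation}
The group $\Lambda$ is \emph{quantizable} if the operators $M_\N(\gamma)$, $\gamma\in\Lambda$, commute for every $\N$. A subtorus, meaning a closed connected subgroup, is \emph{coisotropic} if its tangent space contains its own symplectic orthogonal.

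\begin{theorem}\label{t:general}
Let $\Lambda\leq\Sp(2d,\Z)$ be an abelian subgroup satisfying~\eqref{e:HR}.
\begin{enumerate}
\item Let $\mu\in\Pqm(\Lambda)$. Almost every $\Lambda$-ergodic component of $\mu$ has the form $\frac1J(\mu_1+\dots+\mu_J)$, where each $\mu_j$ is a probability measure invariant under translation by a coisotropic subtorus $T_j$ with finite $\Lambda$-orbit.
\item If no nonzero isotropic subspace of $\Q^{2d}$ has finite $\Lambda$-orbit, then every $\mu\in\Pqm(\Lambda)$ is the Lebesgue measure.
\item If there is such a subspace and $\Lambda$ is quantizable, then some sequence of exact joint eigenfunctions does not equidistribute.
\end{enumerate}
\end{theorem}

No semisimplicity or hyperbolicity is assumed. Part (iii) is a small variant of Kelmer's construction~\cite{Ke}, included to complete the criterion. Corollary~\ref{c:separable} specializes (i) to the general reducible setting of~\cite[\S4.3]{RW}, where it replaces the lower bounds $1/2$ by $1$. Proposition~\ref{p:width} shows that $o$ cannot be replaced by $O$ in~\eqref{e:quasimode}.

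\subsection{Comparison with Hecke operators and with a single quantum map}

Kurlberg and Rudnick~\cite{KR} for $d=1$, and Kelmer~\cite{Ke} in higher dimension, proved equidistribution of joint eigenfunctions of the Hecke group. This group has $\N^{d+o(1)}$ elements, and its size is what makes their averaging argument work. Theorem~\ref{t:irreducible} uses two fixed matrices and needs no assumption on the size of the group they generate modulo $\N$. On the other hand, the arithmetic method gives a rate of convergence and ours does not.

Let now $A$ be as in Theorem~\ref{t:irreducible} and consider eigenfunctions of $M_\N(A)$ alone. Equidistribution is known along a set of integers $\N$ of density one~\cite{KORS}, and along powers of a suitable prime~\cite{BS}. For unrestricted $\N$ one has an entropy bound~\cite{Ri} and, under further assumptions on $A$, full support~\cite{DJ,Kim}. Whether all eigenfunctions of such a single matrix equidistribute when $d\geq2$ is not settled here: the second matrix is essential to our proof. To our knowledge, the bounds of~\cite{RW} were the best available for joint eigenfunctions of a fixed abelian group and unrestricted $\N$.

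\subsection{Organization of the article}

Section~\ref{s:semiclassical} recalls the quantization and the rigidity theorem of Einsiedler and Lindenstrauss~\cite{EL}. As in~\cite{AS,RW}, this theorem reduces the problem to components of zero entropy. We exclude them altogether, without using the entropy bound of~\cite{Ri}.

The idea is as follows. Let $\phi$ be the part of an eigenfunction carried by such a component. The correlation $\gamma\mapsto\langle M_\N(\gamma)\phi,\phi\rangle$ is, up to a phase, a positive definite function with positive mean. In \S\ref{s:uncertainty} we prove an uncertainty principle: roughly, this correlation can be large only if the matrix $\gamma/2\N$ is close to a torsion point modulo $1$. In \S\ref{s:units} we prove that, in rank two, a positive definite function with positive mean must also be large at some $\gamma$ for which this fails. The two statements are combined in \S\ref{s:proofs}, and \S\ref{s:sharp} contains the examples showing sharpness.

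The main tool of \S\ref{s:units} is Schmidt's Subspace Theorem. Corvaja, Rudnick and Zannier~\cite{CRZ}, building on~\cite{BCZ}, applied it to periods of matrices modulo $\N$. Bugeaud and Kim~\cite{BK} applied it to expansions of a number in two bases. These are the closest precedents that we know for Proposition~\ref{p:perimeter}. In \S\ref{s:uncertainty}, we cover a component of small entropy by few cylinder sets and estimate products of the associated projectors, in the spirit of~\cite{An,FN,Br}.

\section{Semiclassical measures for abelian actions}\label{s:semiclassical}

\subsection{Quantum mechanics on the torus}

We use the quantization of~\cite[\S2]{RW}; the construction is detailed in~\cite[\S2]{DJ}. Put $\e(s)=e^{2\pi is}$ and $\omega((q,p),(q',p'))=p\cdot q'-q\cdot p'$. The characters of $\T^{2d}$ are the functions $z\mapsto\e(\omega(a,z))$, $a\in\Z^{2d}$. Their quantizations $U_\N(a)$ are unitary. For $a,b\in\Z^{2d}$ and $\gamma,\gamma'\in\Sp(2d,\Z)$ we have
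\begin{gather}
U_\N(a)U_\N(b)=\e\big(\omega(a,b)/4\N\big)\,U_\N(a+b),\label{e:weyl}\\
M_\N(\gamma)U_\N(a)M_\N(\gamma)^{-1}=U_\N(\gamma a),\qquad M_\N(\gamma\gamma')=\pm M_\N(\gamma)M_\N(\gamma').\label{e:egorov}
\end{gather}

\subsection{Semiclassical measures}

If $\mu$ is a semiclassical measure of $(\psi_k)$, we always pass to a subsequence along which
\begin{equation}\label{e:limit}
\langle U_{\N_k}(a)\psi_k,\psi_k\rangle\longrightarrow\int\e(\omega(a,z))\,d\mu(z)\qquad\text{for all }a\in\Z^{2d}.
\end{equation}
Let $\Lambda\leq\Sp(2d,\Z)$ be abelian. It is then finitely generated. By~\eqref{e:egorov}, it is enough to check~\eqref{e:quasimode} on generators, and every $\mu\in\Pqm(\Lambda)$ is $\Lambda$-invariant. The quantizations of two elements of $\Lambda$ commute or anticommute, and~\eqref{e:quasimode} rules out the second possibility for large $k$.

If $\Lambda'\leq\Lambda$ has finite index, then $\Pqm(\Lambda)\subset\Pqm(\Lambda')$. The joint eigenvalues of $\Lambda'$ are the restrictions of those of $\Lambda$, so~\eqref{e:HR} passes to $\Lambda'$.

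\subsection{A reminder on factors, entropy and rigidity}

To a subgroup $W\leq\Z^{2d}$ we attach the torus $Y_W=\Hom(W,\R/\Z)$ and the surjection
\[
\pi_W:\T^{2d}\to Y_W,\qquad\pi_W(z)(a)=\omega(a,z)\bmod1.
\]
If $W$ is $\Lambda$-invariant, then $\pi_W$ is equivariant for the action $(\gamma\zeta)(a)=\zeta(\gamma^{-1}a)$. Every closed subgroup of $\T^{2d}$ is the kernel of exactly one $\pi_W$. A subtorus is coisotropic if and only if the corresponding $W$ is isotropic.

Entropy always means Kolmogorov--Sinai entropy~\cite{Wa}. A finite invariant measure is said to have zero entropy if it vanishes or if its normalization has zero entropy. We use that entropy is a Borel function of the invariant measure, and that the entropy of an integral of invariant measures is the integral of their entropies.

Let $T$ be a $\Lambda$-invariant subtorus. As in~\cite{RW}, a $\Lambda$-invariant probability measure is \emph{$(T,\Lambda)$-admissible} if it is invariant under translation by $T$ and its image on $\T^{2d}/T$ has zero entropy for every element of $\Lambda$.

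\begin{theorem}[{\cite[Thm.~1.3]{EL}}]\label{t:EL}
Let $\Lambda$ satisfy~\eqref{e:HR} and let $\mu$ be a $\Lambda$-ergodic probability measure on $\T^{2d}$. There are a finite index subgroup $\Lambda'$ and $\Lambda'$-invariant subtori $T_1,\dots,T_J$ such that $\mu=\frac1J\sum_j\mu_j$, where $\mu_j$ is $\Lambda'$-ergodic and $(T_j,\Lambda')$-admissible. The group $\Lambda$ permutes the pairs $(\mu_j,T_j)$ transitively.
\end{theorem}

The hypothesis in~\cite{EL} is that the action has no virtually cyclic factor. It follows from~\eqref{e:HR}, since the complex span of a nonzero invariant subgroup $W$ contains a joint eigenvector. The subgroups in~\cite{EL} need not be connected. We have replaced them by their identity components, which is allowed because finite covers preserve entropy. Transitivity follows from the ergodicity of $\mu$.

\section{Orbits of two independent units}\label{s:units}

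This section is purely arithmetic. Its goal is Theorem~\ref{t:recurrence}.

\subsection{Preliminary conventions}\label{ss:conventions}

Let $K$ be a number field of degree $n$, with ring of integers $\cO$ and set of archimedean places $\mathcal V$. For $w\in\mathcal V$, let $K_w\in\{\R,\C\}$ be the completion, $n_w=[K_w:\R]$, and $|\cdot|_w$ the usual modulus. Then $\cO$ is a lattice in $K_\R=\prod_wK_w$, and
\begin{equation}\label{e:product}
\prod_w|y|_w^{n_w}\geq1\qquad\text{for }y\in\cO\setminus\{0\}.
\end{equation}
Fix multiplicatively independent units $u_1,u_2\in\cO^\times$. Write $u^t=u_1^{t_1}u_2^{t_2}$ for $t\in\Z^2$, and
\[
\chi_w(t)=t_1\log|u_1|_w+t_2\log|u_2|_w\qquad\text{for }t\in\R^2.
\]
We have $\sum_wn_w\chi_w=0$. By Dirichlet's unit theorem, the forms $\chi_w$ span the dual of $\R^2$. We write $|\chi_w|$ for their Euclidean norms.

A place is \emph{hyperbolic} if $\chi_w\neq0$ and \emph{neutral} otherwise. The sum $n_h$ of the $n_w$ over hyperbolic places satisfies $3\leq n_h\leq n$. For $\tau\in[-\infty,\infty)$, set
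\[
D(\tau)=\{x\in K_\R:\ |x|_w\leq e^\tau\text{ for hyperbolic }w,\ |x|_w\leq1\text{ for neutral }w\}.
\]

Fix $r\geq1$. Put $r_w=r$ at neutral places and $r_w=re^{-\tau_1}$ at hyperbolic places, where $\tau_1>0$ is so large that $\prod_w(2r_w)^{n_w}<1$. The \emph{cells} of a point $x\in K_\R$ are the closed convex sets
\[
Z_y(x)=\{t\in\R^2:\ e^{\chi_w(t)}|x-y|_w\leq r_w\text{ for all }w\},\qquad y\in\cO.
\]
They describe the times $t$ at which $u^tx$ is near $\cO$. For $s\in\Z^2$ we have $Z_{u^sy}(u^sx)=Z_y(x)-s$.

\begin{lemma}\label{l:cells}
Set $C_1=n/\sum_wn_w|\chi_w|$ and $C_2=\max_w|\chi_w|$.
\begin{enumerate}
\item The cells of $x$ are pairwise disjoint.
\item If $q\geq2$ is an integer and $x\in q^{-1}\cO\setminus\cO$, then any disc contained in a cell has radius at most $C_1\log q$.
\item If $t\in\Z^2$, $R>0$ and $u^tx\in\cO+rD(-\tau_1-C_2R)$, then the disc of centre $t$ and radius $R$ is contained in a cell.
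\end{enumerate}
\end{lemma}

\begin{proof}
If $t\in Z_y\cap Z_{y'}$, then $|y-y'|_w\leq2r_we^{-\chi_w(t)}$ for all $w$. By~\eqref{e:product}, $y=y'$. If $Z_y$ contains the disc of centre $t$ and radius $R$, then $|x-y|_w\leq r_we^{-\chi_w(t)-R|\chi_w|}$. Applying~\eqref{e:product} to $q(x-y)$ gives (ii). For (iii), choose $y'\in\cO$ with $u^tx-y'\in rD(-\tau_1-C_2R)$. The disc then lies in $Z_y$ with $y=u^{-t}y'$.
\end{proof}

We use the following form of the Subspace Theorem; see~\cite{Sc} and~\cite[\S7.2]{BG}. For $\mathbf z\in\cO^p$, let $\|\mathbf z\|=\max_{w,j}|z_j|_w$.

\begin{theorem}[Schmidt]\label{t:subspace}
Let $p\geq2$ and $\varepsilon>0$. For each $w\in\mathcal V$, let $L_{w,1},\dots,L_{w,p}$ be linearly independent linear forms on $K^p$. Then the vectors $\mathbf z\in\cO^p\setminus\{0\}$ with
\[
\prod_{w}\prod_{j=1}^p|L_{w,j}(\mathbf z)|_w^{n_w}\leq\|\mathbf z\|^{-\varepsilon}
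\]
lie in finitely many proper subspaces of $K^p$.
\end{theorem}

\subsection{The perimeter of the large cells}

A \emph{square} of side $R$ will always be a set $s+[0,R]^2$, with $s\in\Z^2$ and $R$ a positive integer. The important point in the next statement is that $\kappa$ does not depend on $\rho$.

\begin{proposition}\label{p:perimeter}
There is $\kappa=\kappa(K,u_1,u_2)$ with the following property. For every $\rho>0$ there is $R_0$ such that, for every $x\in K_\R$ and every square $Q$ of side $R\geq R_0$,
\[
\sum_y\Per(Z_y(x)\cap Q)\leq\kappa R.
\]
The sum runs over those $y\in\cO$ for which $Z_y(x)\cap Q$ contains a disc of radius $\rho R$.
\end{proposition}

\begin{proof}
Fix $\rho$ and consider points $x_i$ and squares $Q_i$ of sides $R_i\to\infty$. It suffices to show that, along a subsequence, the sum divided by $R_i$ converges to a limit bounded in terms of $K,u_1,u_2$ only. Replacing $x_i$ by some $u^sx_i$, we may assume that $Q_i=[0,R_i]^2$.

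\emph{Step 1: passing to the limit.} Since the cells are disjoint, the sum has at most $\rho^{-2}$ terms. We may assume that their number $m\geq1$ does not depend on $i$, and we call the corresponding integers $y_{1,i},\dots,y_{m,i}$. The cells meet $Q_i$, so
\begin{equation}\label{e:height}
|x_i-y_{j,i}|_w\leq r_w\exp(\sqrt2\,|\chi_w|R_i).
\end{equation}
We may therefore assume that the limits
\[
v_w(j)=-\lim_i R_i^{-1}\log|x_i-y_{j,i}|_w\in(-\infty,+\infty]
\]
exist. They are nonnegative at neutral places. Put
\[
P_j=\{t\in[0,1]^2:\ \chi_w(t)\leq v_w(j)\text{ for all }w\}.
\]
For large $i$, the set $R_i^{-1}(Z_{y_{j,i}}(x_i)\cap Q_i)$ lies in any given neighbourhood of $P_j$ and contains any given compact subset of the interior of $P_j$. Hence $P_j$ contains a disc of radius $\rho$, these convex sets converge to $P_j$, and their perimeters converge. Moreover, the $P_j$ have disjoint interiors. We must bound $\sum_j\Per(P_j)$.

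Let $\mathcal R\subset K^m$ be the space of vectors $(c_j)$ with $\sum_jc_j=0$ and $\sum_jc_jy_{j,i}=0$ for all $i$. Pass to a subsequence for which $\dim\mathcal R$ is maximal. Then any such relation that holds for infinitely many $i$ belongs to $\mathcal R$.

For $I\subset\{1,\dots,m\}$, let $\rk I$ be the dimension of the image of $K^I$ in $K^m/\mathcal R$. Call $I$ \emph{free} if $\rk I=\#I$, and call a maximal free set a \emph{basis}. Singletons are free. All bases have the same cardinality, which we denote by $p+1$. For a linear form $\chi$ on $\R^2$, define
\[
h_j(\chi)=\max_{P_j}\chi,\qquad H(\chi)=\max_{\mathcal B\text{ a basis}}\ \sum_{j\in\mathcal B}h_j(\chi).
\]
The function $H$ is subadditive and positively homogeneous.

\emph{Step 2: the Subspace Theorem.} We claim that
\begin{equation}\label{e:H}
\sum_wn_wH(\chi_w)\leq\kappa_0:=\sqrt2\sum_wn_w|\chi_w|.
\end{equation}
This is clear if $p=0$. Suppose that $p\geq1$ and that~\eqref{e:H} fails. Fix a basis $\{j_0,\dots,j_p\}$ and put
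\[
\mathbf z_i=(y_{j_1,i}-y_{j_0,i},\dots,y_{j_p,i}-y_{j_0,i})\in\cO^p\setminus\{0\}.
\]
By~\eqref{e:height}, $\|\mathbf z_i\|\leq e^{O(R_i)}$.

For each $w$, take a basis $\mathcal B_w$ realizing $H(\chi_w)$, and let $j(w)\in\mathcal B_w$ maximize $h_j(\chi_w)$ on $\mathcal B_w$. For $j\in\mathcal B_w\setminus\{j(w)\}$, the relations in $\mathcal R$ allow us to write
\[
y_{j,i}-y_{j(w),i}=L_{w,j}(\mathbf z_i),
\]
where $L_{w,j}$ is a linear form over $K$ that does not depend on $i$. For fixed $w$, these $p$ forms are linearly independent because $\mathcal B_w$ is free. Both $v_w(j)$ and $v_w(j(w))$ are at least $h_j(\chi_w)$, so
\[
|L_{w,j}(\mathbf z_i)|_w\leq\exp\big(-R_i(h_j(\chi_w)+o(1))\big).
\]
Since $h_{j(w)}(\chi_w)\leq\sqrt2|\chi_w|$, there is $\varepsilon>0$ such that, for large $i$,
\[
\prod_w\prod_j|L_{w,j}(\mathbf z_i)|_w^{n_w}\leq\exp\Big(-R_i\Big(\sum_wn_wH(\chi_w)-\kappa_0+o(1)\Big)\Big)\leq e^{-\varepsilon R_i}.
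\]
If $p=1$, this contradicts~\eqref{e:product}. If $p\geq2$, Theorem~\ref{t:subspace} puts infinitely many $\mathbf z_i$ in one hyperplane. This yields a nonzero element of $\mathcal R$ supported on $\{j_0,\dots,j_p\}$, which is impossible. The claim follows.

\emph{Step 3: the rank along lines.} Fix a hyperbolic place $w_0$ and put $\chi=\chi_{w_0}$. From $-n_{w_0}\chi=\sum_{w\neq w_0}n_w\chi_w$, the subadditivity of $H$ and~\eqref{e:H}, we get
\begin{equation}\label{e:H2}
H(\chi)+H(-\chi)\leq\kappa_0.
\end{equation}
For $s\in\R$, let
\[
I_s^+=\{j:\max_{P_j}\chi>s\},\qquad I_s^-=\{j:\min_{P_j}\chi<s\},\qquad I_s=I_s^+\cap I_s^-.
\]
Thus $I_s$ lists the polygons whose interior meets the line $\{\chi=s\}$. Also $I_s^+\cup I_s^-=\{1,\dots,m\}$.

Run through the indices by decreasing $h_j(\chi)$, and keep an index whenever it increases the rank. This produces a basis $\mathcal B$ with $\#(\mathcal B\cap I_s^+)=\rk I_s^+$ for every $s$. Hence, for $S>\sqrt2|\chi|$,
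\[
H(\chi)\geq\sum_{j\in\mathcal B}h_j(\chi)=\int_{-S}^S\rk I_s^+\,ds-S(p+1).
\]
In the same way, $H(-\chi)\geq\int_{-S}^S\rk I_s^-\,ds-S(p+1)$. The dimension formula for a sum of two subspaces gives $\rk I_s^++\rk I_s^--(p+1)\geq\rk I_s$. Together with~\eqref{e:H2}, this shows that
\begin{equation}\label{e:rank}
\int_\R\rk I_s\,ds\leq\kappa_0.
\end{equation}

\emph{Step 4: from rank to cardinality.} Orient the line $\{\chi=s\}$. For $j\in I_s$, it meets $P_j$ in a nondegenerate segment. These segments do not overlap, so their terminal points $t_j$ are distinct. At most one $t_j$ is the point where the line leaves $[0,1]^2$. For every other $j$, there is a place $w$ such that $\chi_w$ is strictly increasing along the line and $\chi_w(t_j)=v_w(j)$.

The indices attached to the same $w$ have finite and distinct values $v_w(j)$. They form a free set. Indeed, a nonzero element of $\mathcal R$ supported on them would give $\sum_jc_j(x_i-y_{j,i})=0$ in $K_w$ for all $i$. But for large $i$, the term with $c_j\neq0$ and smallest $v_w(j)$ dominates the others.

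It follows that $\#I_s\leq(\#\mathcal V+1)\rk I_s$. By~\eqref{e:rank},
\[
\sum_j\big(\max_{P_j}\chi-\min_{P_j}\chi\big)=\int_\R\#I_s\,ds\leq(\#\mathcal V+1)\kappa_0.
\]
Apply this to two linearly independent forms $\chi_{w_0}$ and $\chi_{w_1}$. Each $P_j$ lies in a parallelogram with sides parallel to their kernels, so its perimeter is at most a fixed multiple of the sum of its two widths. This bounds $\sum_j\Per(P_j)$ as required.
\end{proof}

\subsection{Descent through the scales}

Given $x$ and $\vartheta>0$, we call a square $Q$ of side $R$ \emph{shallow} if none of the sets $Z_y(x)\cap Q$ contains a disc of radius $\vartheta R$.

\begin{lemma}\label{l:shallow}
For every $\eta>0$ there are $\vartheta\in(0,1/2)$ and integers $L\geq2$ and $R_0\geq1$ such that the following holds for all $x\in K_\R$. Let $Q$ be a shallow square whose side $R\geq R_0$ is a multiple of $L$, and divide it into $L^2$ squares of side $R/L$. Then at most $\eta L^2$ of these fail to be shallow.
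\end{lemma}

\begin{proof}
Choose $\vartheta$ and then $L$ so that $\kappa(\vartheta+\sqrt2/L+1/(\vartheta L))\leq\eta$. Let $R_0$ be given by Proposition~\ref{p:perimeter} with $\rho=\vartheta/L$.

A subsquare that is not shallow meets a set $P=Z_y(x)\cap Q$ containing a disc of radius $\vartheta R/L$. It is therefore contained in the neighbourhood of $P$ of radius $\sqrt2R/L$. The area of a planar convex body is at most its inradius times its perimeter. As $Q$ is shallow, $\operatorname{area}P\leq\vartheta R\Per P$. We also have $\Per P\geq2\pi\vartheta R/L$. By Steiner's formula, the neighbourhood has area
\[
\operatorname{area}P+\frac{\sqrt2R}L\Per P+\frac{2\pi R^2}{L^2}\leq\Big(\vartheta+\frac{\sqrt2}L+\frac1{\vartheta L}\Big)R\Per P.
\]
Summing over $P$ and using Proposition~\ref{p:perimeter}, we find that the subsquares in question have total area at most $\eta R^2$.
\end{proof}

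For $\theta\in\T^2$, let $\|\theta\|$ be the larger of the distances of $\theta_1$ and $\theta_2$ to $\Z$. For a measure $\sigma$ on $\T^2$, write $\hat\sigma(t)=\int\e(t\cdot\theta)\,d\sigma(\theta)$. The next result says that the times at which $u^tx$ is away from $\cO$ have a uniform van der Corput property, in the sense of~\cite{KMF}.

\begin{theorem}\label{t:recurrence}
For all $r\geq1$ and $\delta\in(0,1]$ there are $c,\tau_2>0$ with the following property. Let $q\geq2$ be an integer and $x\in q^{-1}\cO\setminus\cO$. Let $\sigma$ be a positive measure on $\T^2$ of mass at most $2$ such that
\[
\sigma\big(\{\|\theta\|\leq c/\log q\}\big)\geq\delta.
\]
Then there is $t\in\Z^2$ with $\re\hat\sigma(t)\geq\delta/4$ and $u^tx\notin\cO+rD(-\tau_2)$.
\end{theorem}

\begin{proof}
Take $\vartheta,L,R_0$ from Lemma~\ref{l:shallow} with $\eta=\delta/480$, and set $R_j=R_0L^j$. For $Q=s+[0,R]^2$, let $\e_Q(\theta)$ be the mean of $\e(t\cdot\theta)$ over $t\in s+\{0,\dots,R-1\}^2$. Put $X(Q)=\re\int\e_Q\,d\sigma$. This is the mean of $\re\hat\sigma$ over the same points.

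\emph{The top scale.} Let $J\geq0$ be minimal with $\vartheta R_J>C_1\log q$. By Lemma~\ref{l:cells}(ii), every square of side $R_J$ is shallow. We have $R_J\leq C_3\log q$, where $C_3$ does not depend on $q$, $x$ or $\sigma$. Set $c=1/(16C_3)$ and $Q^*=[0,R_J]^2$.

If $\|\theta\|\leq c/\log q$, then $\re\e_{Q^*}(\theta)\geq\cos(\pi/4)$. The mean of $X(Q^*-s)$ over $s\in\{0,\dots,R_J-1\}^2$ equals $\int|\e_{Q^*}|^2d\sigma$, which is therefore at least $\delta/2$. So there is a shallow square $Q_J$ of side $R_J$ with $X(Q_J)\geq\delta/2$.

\emph{The descent.} Let $Q'\subset Q$ be squares of sides $R_{j-1}$ and $R_j$. A square of side $R$ satisfies $|\e_Q(\theta)|\leq(2R\|\theta\|)^{-1}$, and $t\mapsto\e(t\cdot\theta)$ varies by at most $4\pi R\|\theta\|$ on it. Hence
\[
|X(Q')-X(Q)|\leq m_j:=\int\min\Big\{2,\ 4\pi R_j\|\theta\|,\ \frac1{R_{j-1}\|\theta\|}\Big\}\,d\sigma(\theta).
\]
Fix $\theta$ and sum the integrand over $j\geq1$. The terms with $R_j\|\theta\|\leq1$ contribute at most $8\pi$, and those with $R_{j-1}\|\theta\|\geq1$ at most $2$. At most one term remains. Thus $\sum_jm_j\leq2(8\pi+4)\leq60$.

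Suppose that $Q_j$ is shallow of side $R_j$, with $j\geq1$. The differences $X(Q')-X(Q_j)$, over its $L^2$ subsquares $Q'$ of side $R_{j-1}$, add up to zero. By Lemma~\ref{l:shallow}, their sum over the shallow subsquares is at least $-\eta L^2m_j$, and there are at least $L^2/2$ shallow subsquares. One of them, which we call $Q_{j-1}$, satisfies
\[
X(Q_{j-1})\geq X(Q_j)-2\eta m_j.
\]

\emph{The bottom scale.} We arrive at a shallow square $Q_0$ of side $R_0$ with $X(Q_0)\geq\delta/2-120\eta=\delta/4$. Pick $t\in Q_0\cap\Z^2$ with $\re\hat\sigma(t)\geq\delta/4$, and set $\tau_2=\tau_1+2C_2R_0$. If $u^tx$ belonged to $\cO+rD(-\tau_2)$, then $Q_0$ would lie in a single cell by Lemma~\ref{l:cells}(iii). Since $\vartheta<1/2$, it would not be shallow.
\end{proof}

\section{An uncertainty principle for factors of zero entropy}\label{s:uncertainty}

In this section $\Lambda$ satisfies~\eqref{e:HR}, and $W\leq\Z^{2d}$ is a $\Lambda$-invariant subgroup that is \emph{not isotropic}. We write $Y=Y_W$, $W_\Q=W\otimes\Q$ and $W_\R=W\otimes\R$.

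\subsection{Reduction to a number field}

In the irreducible case, the field in the following lemma is just $\Q[A]$.

\begin{lemma}\label{l:field}
There are a number field $K$, a homomorphism $\lambda:\Lambda\to\cO^\times$ whose image has rank at least $2$, an element $x_1\in\cO\setminus\{0\}$, and additive maps $\ell_1,\ell_2:\cO\to W$ with the following properties.
\begin{enumerate}
\item For $\alpha,\beta\in\cO$ and $\gamma\in\Lambda$, we have $\omega(\ell_1\alpha,\gamma\ell_2\beta)=\Tr(x_1\lambda(\gamma)\alpha\beta)$.
\item Extend $\ell_1,\ell_2$ linearly to $K_\R$. For $\gamma\in\Lambda$ and $w\in\mathcal V$, the space $\ell_2(K_w)$ lies in the sum of the generalized eigenspaces of $\gamma$ for the eigenvalues of modulus $|\lambda(\gamma)|_w$. The same holds for $\ell_1(K_w)$ with modulus $|\lambda(\gamma)|_w^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the commutative algebra spanned over $\Q$ by $\Lambda$, and let $\mathcal N$ be its nilradical. The algebra is stable under the adjoint $*$ with respect to $\omega$, since $\gamma^*=\gamma^{-1}$. It is a product of local algebras, and each of these contains a copy of its residue field.

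Let $s\geq0$ be maximal such that $\omega(W_\Q,\mathcal N^sW_\Q)\neq0$. Choose $a\in W_\Q$ and $b\in\mathcal N^sW_\Q$ with $\omega(a,b)\neq0$. After decomposing $b$, we may assume that it is fixed by the unit of one local factor. Let $K\subset\mathcal A$ be the copy of the residue field of that factor, and let $\lambda:\mathcal A\to K$ be the projection.

By the maximality of $s$, the nonzero functional $X\mapsto\omega(a,Xb)$ on $\mathcal A$ vanishes on $\ker\lambda$. It therefore equals $X\mapsto\Tr(x_1\lambda(X))$ for some $x_1\in K^\times$. Set $\ell_1\alpha=\alpha^*a$ and $\ell_2\beta=\beta b$. Then (i) holds. Multiplying $a$ and $b$ by a suitable integer, we ensure that $x_1\in\cO$ and $\ell_i(\cO)\subset W$.

The elements $\lambda(\gamma)$ are units because $\gamma^{\pm1}$ are integer matrices. The composition of $\lambda$ with an embedding $K\to\C$ is a joint eigenvalue, so $\lambda(\Lambda)$ has rank at least $2$.

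Finally, let $x\in K_w\subset\mathcal A\otimes\R$, and let $F\in\R[X]$ be the minimal polynomial of the image of $\lambda(\gamma)$ in $K_w$. On the chosen local factor, $\gamma-\lambda(\gamma)$ is nilpotent. Hence $F(\gamma)^mx=0$ for large $m$. Taking adjoints gives $F(\gamma^{-1})^mx^*=0$. This proves (ii).
\end{proof}

Fix $g_1,g_2\in\Lambda$ such that $u_1=\lambda(g_1)$ and $u_2=\lambda(g_2)$ are multiplicatively independent. We use the notation of \S\ref{ss:conventions} for these units and write $g^t=g_1^{t_1}g_2^{t_2}$. Fix also $t_0\in\Z^2$ with $|\chi_w(t_0)|\geq2$ at all hyperbolic places, and put $g=g^{t_0}$. By Lemma~\ref{l:field}(ii), for hyperbolic $w$ and integers $\tau\geq0$,
\begin{equation}\label{e:contraction}
\min_\pm|g^{\pm\tau}\ell_ix|\leq Ce^{-\tau}|x|_w\qquad(x\in K_w,\ i=1,2).
\end{equation}
Let $\Delta$ be a positive integer such that $\Delta x\in\cO$ whenever $x\in K_\R$ and $\Tr(x\cO)\subset\Z$.

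\begin{lemma}\label{l:atoms}
There is a finite Borel partition $\mathcal Q$ of $Y$ with the following property. If $\tau\geq1$ is an integer and $\zeta,\zeta'$ lie in the same atom of $\mathcal Q_\tau=\bigvee_{|s|\leq\tau}g^s\mathcal Q$, then:
\begin{enumerate}
\item $\re\e\big((\zeta-\zeta')(\ell_2\beta)\big)\geq1/2$ for all $\beta\in\cO\cap D(\tau)$;
\item there is $z\in\Delta^{-1}D(-\tau)$ such that $(\zeta-\zeta')(\ell_1\alpha)=\Tr(z\alpha)\bmod1$ for all $\alpha\in\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y=W_\R^*/\Hom(W,\Z)$ and take for $\mathcal Q$ a partition into sets of diameter less than $\rho$. For $|s|\leq\tau$, the point $g^s(\zeta-\zeta')$ has a lift $v_s\in W_\R^*$ of norm less than $\rho$. If $\rho$ is small, the lattice vector $v_{s+1}-gv_s$ must vanish. So $v=v_0$ satisfies $|g^sv|<\rho$ for $|s|\leq\tau$.

Now $v(a)=(g^sv)(g^sa)$. By~\eqref{e:contraction}, for $x\in K_w$ we obtain $|v(\ell_ix)|\leq C'\rho e^{-\tau}|x|_w$ if $w$ is hyperbolic. If $w$ is neutral, we simply have $|v(\ell_ix)|\leq C'\rho|x|_w$. For $\rho$ small, independently of $\tau$, it follows that $|v\circ\ell_2|\leq1/6$ on $D(\tau)$, and that $v\circ\ell_1=\Tr(z\,\cdot)$ with $z\in\Delta^{-1}D(-\tau)$.
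\end{proof}

\subsection{Large correlations force approximate periodicity}

Let $(\psi_k)$ be unit vectors satisfying~\eqref{e:limit}, where $\mu$ is $\Lambda$-invariant, and put $\bar\mu=(\pi_W)_*\mu$. Let $S\subset Y$ be a $g$-invariant Borel set such that $\bar\mu|_S$ has zero entropy for $g$. Given $\eta\in(0,1)$, choose a trigonometric polynomial $f:Y\to[0,1]$ and define $\phi_k$ by
\begin{equation}\label{e:phi}
\|f-\mathbf 1_S\|_{L^2(\bar\mu)}\leq\eta,\qquad\phi_k=\Op_{\N_k}(f\circ\pi_W)\psi_k.
\end{equation}

\begin{proposition}\label{p:uncertainty}
There are $x_0\in\cO\setminus\{0\}$ and $r\geq1$ with the following property. Let $\gamma_k\in\Lambda$ be any sequence such that
\[
|\langle M_{\N_k}(\gamma_k)\phi_k,\phi_k\rangle|\geq5\eta\qquad\text{for all large }k.
\]
Then the sequence $x_0\lambda(\gamma_k)/2\N_k$ has an accumulation point in $K_\R/\cO$ that lies in the image of $rD(-\infty)$.
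\end{proposition}

If there is no neutral place, this image is the single point $0$.

\begin{proof}
We will increase an integer $\tau_0$ finitely many times. It will never depend on the sequence $(\gamma_k)$.

\emph{Step 1: covering $S$.} Let $\mathcal C_\tau$ be the set of atoms $C$ of $\mathcal Q_\tau$ with $\bar\mu(C\cap S)\geq e^{-\tau/4n}$. Then $\#\mathcal C_\tau\leq e^{\tau/4n}$. Let $S_\tau$ be the part of $S$ covered by these atoms. Since the entropy vanishes,
\[
\bar\mu(S\setminus S_\tau)\leq-\frac{4n}\tau\sum_{C\in\mathcal Q_\tau}\bar\mu(C\cap S)\log\bar\mu(C\cap S)\longrightarrow0.
\]
Hence $\|f-\mathbf 1_{S_\tau}\|_{L^2(\bar\mu)}\leq2\eta$ for $\tau\geq\tau_0$.

\emph{Step 2: two limiting representations.} Fix a nonprincipal ultrafilter on the indices $k$. In this proof, limits in $k$ are taken along it. Let $\mathcal H$ be the ultraproduct of the spaces $\mathcal H_{\N_k}$. It consists of bounded sequences, with the limit of the inner products, modulo sequences of norm zero. By~\eqref{e:weyl}, the formulas
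\[
U(a)=\big(U_{\N_k}(a)\big)_k,\qquad V(a)=\big(U_{\N_k}(\gamma_ka)\big)_k
\]
define two unitary representations of the abelian group $W$ on $\mathcal H$. They satisfy
\[
U(a)V(b)=\e(\Theta(a,b))V(b)U(a),\qquad\Theta(a,b)=\lim_k\frac{\omega(a,\gamma_kb)}{2\N_k}\in\R/\Z.
\]
Let $E$ and $E'$ be their spectral resolutions, which are projection-valued measures on $Y$. The commutation relation shows that $V(b)$ maps the range of $E(C)$ onto that of $E(C+\Theta(\cdot,b))$. In particular,
\begin{equation}\label{e:shift}
E(C)V(b)E(C)\neq0\quad\Longrightarrow\quad\Theta(\cdot,b)\in C-C.
\end{equation}

Put $\Psi=(\psi_k)_k$ and $\Psi'=(M_{\N_k}(\gamma_k)\psi_k)_k$. By~\eqref{e:limit} and~\eqref{e:egorov}, the spectral measure of $\Psi$ for $U$ and that of $\Psi'$ for $V$ are both equal to $\bar\mu$. Moreover, $f(U)\Psi=(\phi_k)_k$ and $f(V)\Psi'=(M_{\N_k}(\gamma_k)\phi_k)_k$. So $|\langle f(V)\Psi',f(U)\Psi\rangle|\geq5\eta$. Replacing $f$ by $\mathbf 1_{S_\tau}$ in both places costs at most $4\eta$. For $\tau\geq\tau_0$ we therefore have
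\begin{equation}\label{e:lower}
\eta\leq\|E(S_\tau)E'(S_\tau)\|\leq\sum_{C,C'\in\mathcal C_\tau}\|E(C)E'(C')\|.
\end{equation}

\emph{Step 3: a pair of atoms.} Let $\xi\in K_\R$ be a lift of $\lim_kx_1\lambda(\gamma_k)/2\N_k\in K_\R/\cO$. By Lemma~\ref{l:field}(i), $\Theta(\ell_1\alpha,\ell_2\beta)=\Tr(\xi\alpha\beta)\bmod1$. Let $\Omega=\cO\cap D(\tau)$, and let $p_\tau$ be the proportion of pairs $(\beta,\beta')\in\Omega^2$ such that
\begin{equation}\label{e:pairs}
\Delta\xi(\beta-\beta')\in\cO+D(-\tau).
\end{equation}
Take $C,C'\in\mathcal C_\tau$ and $\zeta'\in C'$, and set
\[
G(\zeta)=\frac1{\#\Omega}\sum_{\beta\in\Omega}\e\big((\zeta-\zeta')(\ell_2\beta)\big).
\]
By Lemma~\ref{l:atoms}(i), $\mathbf 1_{C'}\leq4|G|^2$. Consequently
\[
\|E(C)E'(C')\|^2\leq4\big\|E(C)\,|G|^2(V)\,E(C)\big\|\leq\frac4{(\#\Omega)^2}\sum_{\beta,\beta'\in\Omega}\big\|E(C)V(\ell_2(\beta-\beta'))E(C)\big\|.
\]
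Suppose that the term $(\beta,\beta')$ is nonzero. By~\eqref{e:shift} and Lemma~\ref{l:atoms}(ii), there is $z\in\Delta^{-1}D(-\tau)$ with $\Tr((\xi(\beta-\beta')-z)\cO)\subset\Z$. This implies~\eqref{e:pairs}. Hence $\|E(C)E'(C')\|^2\leq4p_\tau$, and~\eqref{e:lower} gives
\[
p_\tau\geq\tfrac14\eta^2e^{-\tau/n}\qquad\text{for all }\tau\geq\tau_0.
\]

\emph{Step 4: good approximations at every scale.} Some translate of $\frac12D(\tau)$ contains at least $\operatorname{vol}(\frac12D(\tau))/\operatorname{vol}(K_\R/\cO)$ points of $\cO$. Taking differences, we get $\#\Omega\geq c_1e^{n_h\tau}$ with $c_1=c_1(K)>0$. For a suitable $\beta'$, at least $\frac14c_1\eta^2e^{(n_h-1/n)\tau}$ elements $\beta\in\Omega$ thus satisfy~\eqref{e:pairs}.

On the other hand, $D(\tau)$ is covered by $O(e^{(n_h-n_h/n)\tau})$ translates of $\frac12D(\tau/n)$. Since $n_h>1$, two of these elements $\beta$ lie in the same translate once $\tau_0$ is large enough. Their difference provides, for every $\tau\geq\tau_0$, a relation
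\[
\Delta\xi\,b_\tau=a_\tau+z_\tau,\qquad a_\tau\in\cO,\quad 0\neq b_\tau\in\cO\cap D(\tau/n),\quad z_\tau\in2D(-\tau).
\]

\emph{Step 5: the approximations coincide.} We follow the classical proof that a singular real number is rational. The algebraic integer
\[
a_\tau b_{\tau+1}-a_{\tau+1}b_\tau=z_{\tau+1}b_\tau-z_\tau b_{\tau+1}
\]
lies in $4D(-\tau+(\tau+1)/n)$. By~\eqref{e:product}, it vanishes for all $\tau\geq\tau_0$ if $\tau_0$ is large enough. So $a_\tau/b_\tau$ does not depend on $\tau$.

Again by~\eqref{e:product}, $|b_\tau|_w\geq e^{-(n-1)\tau/n}$. At a hyperbolic place we deduce that
\[
|\Delta\xi-a_{\tau_0}/b_{\tau_0}|_w=|z_\tau|_w/|b_\tau|_w\leq2e^{-\tau/n}\longrightarrow0.
\]
Thus $z_{\tau_0}$ vanishes at all hyperbolic places, and $b_{\tau_0}\Delta\xi\in\cO+2D(-\infty)$.

Let $b$ be the product of all nonzero elements of the finite set $\cO\cap D(\tau_0/n)$. It is a multiple of $b_{\tau_0}$, so $b\Delta\xi\in\cO+rD(-\infty)$ for some $r\geq1$ that depends only on this finite set. The proposition follows with $x_0=b\Delta x_1$.
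\end{proof}

\section{Rigidity of semiclassical measures}\label{s:proofs}

\subsection{Zero entropy occurs only on isotropic factors}

\begin{proposition}\label{p:key}
Let $\Lambda$ satisfy~\eqref{e:HR} and let $\mu\in\Pqm(\Lambda)$. Let $W\leq\Z^{2d}$ be $\Lambda$-invariant and not isotropic, and put $\bar\mu=(\pi_W)_*\mu$. If $S\subset Y_W$ is a $\Lambda$-invariant Borel set and $\bar\mu|_S$ has zero entropy for every element of $\Lambda$, then $\bar\mu(S)=0$.
\end{proposition}

\begin{proof}
Suppose that $m=\bar\mu(S)>0$, and set $\delta=m^2/5$ and $\eta=\delta/20$. Let $(\psi_k)$ be joint quasimodes satisfying~\eqref{e:limit}. We use the notation of \S\ref{s:uncertainty}, with $f$ and $\phi_k$ as in~\eqref{e:phi}. Let $x_0$ and $r$ be given by Proposition~\ref{p:uncertainty}. Let $c$ and $\tau_2$ be given by Theorem~\ref{t:recurrence} for the parameters $2r$ and $\delta$. By~\eqref{e:weyl} and~\eqref{e:limit},
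\[
\|\phi_k\|^2\to\int f^2\,d\bar\mu\leq1,\qquad\langle\phi_k,\psi_k\rangle\to\int f\,d\bar\mu\geq m-\eta\geq m/2.
\]

For large $k$, the unitary operators $\tilde M_j=e^{-i\beta_k(g_j)}M_{\N_k}(g_j)$, $j=1,2$, commute. We parametrize their joint eigenvalues as $(\e(\theta_1),\e(\theta_2))$ with $\theta\in\T^2$. Let $\sigma_k$ be the spectral measure of $\phi_k$. Its mass is at most $2$ for large $k$, and
\[
|\hat\sigma_k(t)|=|\langle M_{\N_k}(g^t)\phi_k,\phi_k\rangle|\qquad(t\in\Z^2).
\]
Let $\Pi_k$ be the spectral projector on $\{\|\theta\|\leq c/\log(2\N_k)\}$. By~\eqref{e:quasimode},
\[
\|(1-\Pi_k)\psi_k\|^2\leq\Big(\frac{\log(2\N_k)}{4c}\Big)^2\sum_{j=1}^2\|(\tilde M_j-1)\psi_k\|^2\longrightarrow0.
\]
Hence $\|\Pi_k\phi_k\|\geq|\langle\phi_k,\Pi_k\psi_k\rangle|\geq m/2-o(1)$. So, for large $k$,
\[
\sigma_k\big(\{\|\theta\|\leq c/\log(2\N_k)\}\big)\geq\delta.
\]

For large $k$ we also have $x_0/2\N_k\notin\cO$. Theorem~\ref{t:recurrence}, with $q=2\N_k$, then provides $\gamma_k=g^{t_k}$ such that
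\[
|\langle M_{\N_k}(\gamma_k)\phi_k,\phi_k\rangle|\geq\delta/4=5\eta,\qquad\frac{x_0\lambda(\gamma_k)}{2\N_k}\notin\cO+2rD(-\tau_2).
\]
Since $2rD(-\tau_2)$ is a neighbourhood of $rD(-\infty)$, this contradicts Proposition~\ref{p:uncertainty}.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{t:general}(i) and (ii)]
Consider the pairs $(\Lambda',W)$ where $\Lambda'\leq\Lambda$ has finite index and $W\leq\Z^{2d}$ is $\Lambda'$-invariant and not isotropic. There are countably many of them.

For such a pair, fix a surjection $\Z^s\to\Lambda'$ and form empirical measures by averaging over the cubes $[-R,R]^s$. Let $S_{\Lambda',W}\subset Y_W$ be the set of points whose empirical measures converge, as $R\to\infty$, to a measure with zero entropy for every element of $\Lambda'$. This set is Borel and $\Lambda'$-invariant. The pointwise ergodic theorem has two consequences. First, the restriction of any $\Lambda'$-invariant measure to $S_{\Lambda',W}$ is an integral of measures of zero entropy, and so has zero entropy. Second, a $\Lambda'$-ergodic measure with zero entropy for every element of $\Lambda'$ gives full mass to $S_{\Lambda',W}$.

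By the first fact and Proposition~\ref{p:key} applied to $\Lambda'$, the set $\pi_W^{-1}(S_{\Lambda',W})$ is $\mu$-null. Almost every $\Lambda$-ergodic component of $\mu$ therefore vanishes on all of these sets. Write such a component as $\frac1J\sum_j\mu_j$, with $\Lambda'$ and $T_j$ as in Theorem~\ref{t:EL}, and write $T_j=\ker\pi_{W_j}$. The measure $(\pi_{W_j})_*\mu_j$ is $\Lambda'$-ergodic and has zero entropy. If $W_j$ were not isotropic, the second fact would show that $\mu_j$ gives full mass to $\pi_{W_j}^{-1}(S_{\Lambda',W_j})$, a contradiction. So each $T_j$ is coisotropic, which proves (i).

The subspace $W_j\otimes\Q$ is isotropic and has finite $\Lambda$-orbit. Under the hypothesis of (ii) it is zero. Then $T_j=\T^{2d}$, and $\mu_j$ is the Lebesgue measure.
\end{proof}

\subsection{The case of simple eigenvalues}

\begin{corollary}\label{c:separable}
Let $A\in\Sp(2d,\Z)$ be such that no ratio of its eigenvalues is a root of unity. Let $\Lambda\leq\Sp(2d,\Z)$ be an abelian subgroup that contains $A$ and satisfies~\eqref{e:HR}. Then every $\mu\in\Pqm(\Lambda)$ is a convex combination of $(T,\Lambda)$-admissible measures, where $T$ runs over the finitely many coisotropic $A$-invariant subtori.
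\end{corollary}

\begin{proof}
Every nonzero power $A^k$ has simple eigenvalues. It thus has finitely many invariant subspaces, and every element of $\Lambda$ is a rational polynomial in $A^k$. A subtorus invariant under a finite index subgroup of $\Lambda$ is therefore $\Lambda$-invariant.

In the preceding proof, transitivity now gives $T_1=\dots=T_J$. So almost every ergodic component of $\mu$ is $(T,\Lambda)$-admissible for some coisotropic $A$-invariant $T$. It remains to group the components according to $T$.
\end{proof}

The groups in the main reducible theorem of~\cite[\S4.3]{RW} satisfy~\eqref{e:HR}, by the rank computations of~\cite[\S3]{RW}. In the notation used there, Corollary~\ref{c:separable} says that $\alpha_I=0$ unless $I$ contains every symplectic block $V_i$ and at least one member of each isotropic pair $\overline W_j,\overline W_j^*$.

\begin{proof}[Proof of Theorem~\ref{t:irreducible}]
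The group $\Lambda=\langle A,B\rangle\simeq\Z^2$ lies in the field $\Q[A]$. Its joint eigenvalues are restrictions of embeddings of this field, so they are injective and~\eqref{e:HR} holds. The only $A$-invariant subtori are $\{0\}$ and $\T^{2d}$, and only the second is coisotropic. We conclude by Corollary~\ref{c:separable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lagrangian}]
The joint eigenvalues of $\langle A,B\rangle$ are given by the embeddings of the field $\Q[\tilde A]$ and by their reciprocals, so~\eqref{e:HR} holds. The characteristic polynomial of $A$ is a product of two distinct irreducible factors. The coisotropic invariant subtori are thus $\T^{2d}$, $\{0\}\times\T^d$ and $\T^d\times\{0\}$. The corresponding admissible measures are $\Leb_{\T^{2d}}$, $\nu_1\otimes\Leb_{\T^d}$ and $\Leb_{\T^d}\otimes\nu_2$, with $\nu_1$ and $\nu_2$ of zero entropy. We conclude by Corollary~\ref{c:separable}.
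\end{proof}

\section{Sharpness and some examples}\label{s:sharp}

Some assumption on the rank is needed in Theorem~\ref{t:general}, in view of the scarred eigenfunctions of~\cite{FNDB}. We now show that the condition on isotropic subspaces and the width in~\eqref{e:quasimode} are optimal.

\subsection{Isotropic subspaces}

\begin{proof}[Proof of Theorem~\ref{t:general}(iii)]
Let $W_1,\dots,W_J$ be the intersections with $\Z^{2d}$ of the subspaces in a finite orbit of nonzero isotropic subspaces. By~\eqref{e:weyl}, $U_\N$ restricts to a representation of $W_j$. Let $P_j$ be the orthogonal projector on its fixed vectors.

We have $P_j\neq0$. Indeed, some element of $\Sp(2d,\Z)$ maps $W_j$ into $\{0\}\times\Z^d$. The operator $U_\N((0,p))$ is multiplication by $\e(p\cdot x)$, and it fixes the Dirac comb $\sum_{x\in\Z^d}\delta_x\in\mathcal H_\N$.

Conjugation by the operators $M_\N(\gamma)$, $\gamma\in\Lambda$, permutes the $P_j$ transitively. So $\sum_jP_j$ commutes with these operators, and its top eigenspace contains a unit joint eigenfunction $\psi_\N$. The top eigenvalue is at least $1$, and $\|P_j\psi_\N\|$ does not depend on $j$. Hence $\|P_1\psi_\N\|^2\geq1/J$.

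For every finite nonempty $F\subset W_1$, the mean of $U_\N(a)\psi_\N$ over $a\in F$ has norm at least $\|P_1\psi_\N\|$. Any semiclassical measure $\mu$ of this sequence thus satisfies
\[
\int\Big|\frac1{\#F}\sum_{a\in F}\e(\omega(a,z))\Big|^2d\mu(z)\geq\frac1J.
\]
Letting $F$ run through growing cubes of $W_1$, we find that the proper subtorus $\ker\pi_{W_1}$ has mass at least $1/J$.
\end{proof}

\subsection{The width of the quasimodes}

The following is a version for two matrices of the usual logarithmic quasimode construction~\cite{FNDB}.

\begin{proposition}\label{p:width}
Let $A,B\in\Sp(2d,\Z)$ generate a quantizable abelian group. There are unit vectors $\psi_\N\in\mathcal H_\N$ that satisfy~\eqref{e:quasimode} with $O(1/\log\N)$ in place of $o(1/\log\N)$, and whose only semiclassical measure is $\delta_0$.
\end{proposition}

\begin{proof}
Let $a_1,\dots,a_{2d}$ be the standard basis of $\Z^{2d}$. On $\ell^2((\Z/2\N\Z)^d)$, the $U_\N(a_j)$ are the unit shifts and the multiplications by $\e(x_j/2\N)$. Let $\varphi$ be a normalized product of tent functions of width $\sqrt\N$ centred at $0$. Then $\|U_\N(a_j)\varphi-\varphi\|=O(\N^{-1/2})$. By~\eqref{e:weyl}, $\|U_\N(a)\varphi-\varphi\|=O(\N^{-1/4})$ for $|a|\leq\N^{1/4}$.

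Take $R=\lfloor c\log\N\rfloor$, with $c$ so small that $\|A^{t_1}B^{t_2}\|\leq\N^{1/4}$ on $[-R,R]^2$. For $t$ in this square, the vector $\varphi_t=M_\N(A)^{t_1}M_\N(B)^{t_2}\varphi$ satisfies $\|U_\N(a_j)\varphi_t-\varphi_t\|=O(\N^{-1/4})$.

Let $F:\Z^2\to\R$ be a product of tent functions supported in $[-R,R]^2$, with $\|F\|_{\ell^2}=1$ and with discrete gradient of $\ell^2$ norm $O(1/R)$. For $\theta\in\T^2$, set $\Phi_\theta=\sum_tF(t)\e(-t\cdot\theta)\varphi_t$ and
\[
\mathcal E(\theta)=\|(M_\N(A)-\e(\theta_1))\Phi_\theta\|^2+\|(M_\N(B)-\e(\theta_2))\Phi_\theta\|^2+\sum_j\|(U_\N(a_j)-1)\Phi_\theta\|^2.
\]
By Parseval's identity, $\int\|\Phi_\theta\|^2d\theta=1$ and $\int\mathcal E(\theta)\,d\theta=O(R^{-2})$. So there is $\theta$ with $\Phi_\theta\neq0$ and $\mathcal E(\theta)=O(R^{-2})\|\Phi_\theta\|^2$. The vectors $\psi_\N=\Phi_\theta/\|\Phi_\theta\|$ are quasimodes of the required width. They satisfy $\langle U_\N(a_j)\psi_\N,\psi_\N\rangle\to1$ for all $j$, which forces the limit measure to be $\delta_0$.
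\end{proof}

\end{document}
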